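\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\musrb}{\mu_{\mathrm{SRB}}}
\newcommand{\cell}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Maximal Entropy for Sinai Billiard Maps by Counting]{The Measure of Maximal Entropy of Finite Horizon Sinai Billiard Maps: A Proof by Counting}
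\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the following theorem of Baladi and Demers. A finite horizon Sinai billiard map has a unique measure of maximal entropy, which is Bernoulli, has full support, and differs from the smooth invariant measure unless every non grazing periodic orbit has Lyapunov exponent equal to the topological entropy. We show that most pairs of itineraries can be concatenated after changing a bounded number of symbols, and we deduce the theorem by counting words. Their sparse recurrence condition is not needed. Without that condition, uniqueness and full support are due to Climenhaga and Day, while the Bernoulli property appears to be new.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Measures of Maximal Entropy and Dispersing Billiards}

A mixing Anosov diffeomorphism has exactly one invariant probability measure of maximal entropy. There are two classical routes to this measure which avoid Markov partitions. Margulis \cite{Ma} builds it from measures on stable and unstable leaves. Bowen \cite{Bo} counts orbit segments, using the fact that any number of them can be glued into a single orbit.

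The collision map $T$ of a Sinai billiard \cite{Si} is uniformly hyperbolic, but it is discontinuous because of grazing collisions. The singularities cut invariant manifolds at all scales, and this obstructs both routes. Baladi and Demers \cite{BD} introduced a topological entropy $h_*$ for finite horizon tables. Under a condition of sparse recurrence to the singularities, they proved that a unique invariant measure has entropy $h_*$, and that it is Bernoulli and fully supported. Their measure is a product of eigenvectors of a transfer operator on anisotropic Banach spaces.

Existence for every finite horizon table was obtained by Carrand \cite{Ca}. The closest work to ours is that of Climenhaga and Day \cite{CD}, who proved existence, uniqueness, full support and multiple mixing for every such table. They code $T$ by a subshift, establish counting bounds along the lines of \cite{BD}, and construct the measure as a product of two Hausdorff measures. Mixing then comes from local product structure and a Hopf argument, and uniqueness from a nonuniform Gibbs bound on leaves. They leave open the Kolmogorov and Bernoulli properties in the absence of sparse recurrence.

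Both \cite{BD} and \cite{CD} construct the measure through leafwise measures, in the spirit of Margulis. The present paper follows Bowen's route instead.

\subsection{Summary of Main Results}

Theorem~\ref{thm:main} contains all the conclusions of the main theorem of Baladi and Demers \cite[Theorem~2.4]{BD}, and it applies to every finite horizon table. Theorem~\ref{thm:nbhd} is a complement. It recovers their bound on the measure of neighbourhoods of the singularity sets, and thus the adaptedness of the measure under sparse recurrence.

No result of \cite{BD}, \cite{Ca} or \cite{CD} is used. About billiards we assume four classical facts, stated in Section~\ref{sec:facts} and also used in \cite{BD}: cone hyperbolicity, continuation of singularity curves, the linear complexity bound, and mixing of the smooth measure. Beyond these, we need no Banach spaces, leafwise measures, invariant manifolds, Cantor rectangles, absolute continuity of holonomies, or Hopf argument.

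\subsection{Splicing Two Words --- Organisation of the Paper}

The proof rests on one property of the set of itineraries: \emph{most pairs of words can be concatenated after altering a bounded number of letters next to the junction.} We call this splicing. It implies at once that there are at most $Ce^{nh_*}$ words of length $n$. If there were two ergodic measures of maximal entropy, we could splice a word typical for the first to a word typical for the second. Moving the junction would then produce too many words. The same counting bound says that past and future have finite mutual information, and this leads to the Bernoulli property.

The results are stated in Section~\ref{sec:full}. Section~\ref{sec:cells} codes the billiard, and shows that a typical word describes a large set of trajectories once a few letters are deleted. Section~\ref{sec:cross} shows that a long unstable curve crosses a long stable curve after a bounded time, and deduces splicing. Section~\ref{sec:shift} is about subshifts only. We return to the billiard and conclude in Section~\ref{sec:measure}.

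Several ideas come from earlier work. Obtaining supermultiplicativity from long cells and the mixing of the smooth measure is the strategy of \cite[\S5]{BD}. Lemma~\ref{lem:words} is a variant of \cite[Lemma~3.1]{BD}, and the count of short cells in Lemma~\ref{lem:trim} resembles that in \cite[\S7.7]{BD}. Passing to a subshift is as in \cite{CD}, and deleting a bad prefix or suffix is as in \cite{CT}. That gluing \emph{two} words suffices for uniqueness was discovered by Pavlov \cite[\S3]{Pa}. Our Lemma~\ref{lem:unique} adapts his argument, and our Gibbs bounds are derived as in \cite{Bo,CT,Pa}. Lemma~\ref{lem:bern} belongs to a circle of results on weak Bernoulli processes \cite{Le,Br,Be}. Finally, Proposition~\ref{prop:cross} replaces the rectangle lemmas of \cite[Chapter~7]{CM}, and its proof uses a simple case of the tail bound of Sinai and Chernov \cite{SC}.

\section{Full Statement of Main Results}
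\label{sec:full}

\subsection{The Billiard Map and its Entropy $h_*$}

Let $B_1,\dots,B_D\subset\mathbb T^2$ be disjoint closed convex scatterers whose boundaries are $C^3$ with positive curvature. We assume \emph{finite horizon}: no trajectory avoids all non tangential collisions. The phase space $M$ is the disjoint union of the cylinders $\partial B_i\times[-\frac\pi2,\frac\pi2]$, with coordinates $r$ (arclength) and $\vf$ (outgoing angle with the normal). Each cylinder has its flat metric, and distinct cylinders are declared far apart. We write $\cN_\ve(Z)$ for the open $\ve$-neighbourhood of $Z$.

Grazing collisions count as collisions, so the collision map $T:M\to M$ is a Borel bijection. The isometry $\cI(r,\vf)=(r,-\vf)$ conjugates $T$ to $T^{-1}$; we call this symmetry time reversal. Put
\[
\cS_0=\{|\vf|=\pi/2\},\qquad \cS_{\pm n}=\bigcup_{i=0}^nT^{\mp i}\cS_0,\qquad M'=M\setminus\bigcup_{n\in\bZ}\cS_n .
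\]
Let $\cM_0^n$ and $\cM_{-n}^0$ be the sets of connected components of $M\setminus\cS_n$ and of $M\setminus\cS_{-n}$. We call their elements \emph{cells}. Following \cite{BD}, set
\[
h_*=\limsup_{n\to\infty}\frac1n\log\#\cM_0^n .
\]
The smooth invariant probability measure $\musrb$ is proportional to $\cos\vf\,dr\,d\vf$.

\subsection{The Measure $\mu_*$}

\begin{theorem}[Measure of Maximal Entropy]\label{thm:main}
For every finite horizon Sinai billiard, the following hold.
\begin{enumerate}
\item[(a)] Every $T$-invariant Borel probability measure on $M$ has entropy at most $h_*$, and exactly one of them, $\mu_*$, has entropy $h_*$.
\item[(b)] The system $(T,\mu_*)$ is Bernoulli.
\item[(c)] Every nonempty open set has positive $\mu_*$-measure.
\item[(d)] If some $x\in M'$ has period $p$ and $\lambda_x:=\frac1p\log|\det(DT^{-p}|_{E^s}(x))|\ne h_*$, then $\mu_*\ne\musrb$.
\end{enumerate}
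\end{theorem}

Parts (a) and (b) are proved in Section~\ref{sec:ab}, and parts (c) and (d) in Section~\ref{sec:cd}.

For the second result, fix $\vf_0<\pi/2$, $n_0\ge1$ and $s_0\in(0,1]$ such that, among any $n_0$ consecutive collisions, at most $s_0n_0$ satisfy $|\vf|>\vf_0$. The sparse recurrence condition of \cite{BD} is that $h_*>s_0\log2$ for some such choice.

\begin{theorem}[Neighbourhoods of Singularities]\label{thm:nbhd}
Let $\gamma>0$ satisfy $2^{s_0\gamma}<e^{h_*}$, and let $k\in\bZ$. There is $C$ such that $\mu_*(\cN_\ve(\cS_k))\le C|\log\ve|^{-\gamma}$ for all $\ve\in(0,1)$. In particular, if $h_*>s_0\log2$, then $\mu_*$ is adapted: $\int|\log d(x,\cS_{\pm1})|\,d\mu_*<\infty$.
\end{theorem}

This is proved in Section~\ref{sec:nbhd}.

\subsection{Classical Facts about Dispersing Billiards}
\label{sec:facts}

Let $\cK_{\min}$ and $\cK_{\max}$ be the extreme curvatures of the scatterers, and let $\tau_{\min}$ be the shortest free flight. An \emph{unstable curve} is a Lipschitz graph over an interval, in the strip covering a cylinder, all of whose chords have slope $\Delta\vf/\Delta r$ in $[\cK_{\min},\cK_{\max}+1/\tau_{\min}]$. We also use this name for its projection to $M$. A \emph{stable curve} is the image of an unstable curve under $\cI$. The lengths $|W|$ of all these curves are uniformly bounded. Below, $c$ and $C$ denote positive constants which may change from line to line.

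\begin{enumerate}
\item[(F1)] \emph{Hyperbolicity} \cite[\S2.11, \S4.4]{CM}. The map $T:M\setminus\cS_1\to M\setminus\cS_{-1}$ is a $C^2$ diffeomorphism. There are $\Lambda>1$ and $C_1\in(0,1]$ with the following property. If $n\ge1$ and $W\subset M\setminus\cS_n$ is an unstable curve or a horizontal segment, then $T^nW$ is an unstable curve and $|T^nW|\ge C_1\Lambda^n|W|$.\footnote{For horizontal segments, the formula for $DT$ shows that the image of $(1,0)$ has an unstable slope and norm at least $\tau_{\min}\cK_{\min}$.}
\item[(F2)] \emph{Continuation of singularities} \cite[Propositions~4.45 and 4.47]{CM}. For $n\ge1$, the set $\cS_n$ is the union of $\cS_0$ and finitely many stable curves, possibly overlapping, each of which joins the two boundary circles of a cylinder. The set $\cM_0^n$ is finite.
\item[(F3)] \emph{Linear complexity} (\cite[\S8]{BSC}, \cite[Lemma~5.2]{Ch}). There is $K$ such that, for $n\ge1$, no point lies in the closure of more than $Kn$ cells of $\cM_0^n$.\footnote{The usual statement bounds by a multiple of $n$ the number of smooth arcs of $\cS_n$ meeting at a point. Each cell adjacent to the point contains one of the sectors between these arcs.} By compactness, every set whose diameter is small enough, in terms of $n$, meets at most $Kn$ of these cells.
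\item[(F4)] \emph{Mixing} (\cite{Si}, \cite[Chapter~6]{CM}). The system $(T,\musrb)$ is mixing.
\end{enumerate}
We use the time reversed statements freely. Note that $M'$ is dense, by (F2).

We say that a curve $W$ has \emph{radius at least $t$ at $y\in W$} if both components of $W\setminus\{y\}$ have length at least $t$. The bounds on slopes give a constant $C_0\ge 1$ with the following two properties in each strip.
\begin{enumerate}
\item[(T1)] If $U$ is an unstable curve and $S$ is a stable curve or a horizontal line, then $\diam(\cN_\ve(U)\cap\cN_\ve(S))\le C_0\ve$.
\item[(T2)] Suppose an unstable curve and a stable curve have radius at least $C_0\ve$ at two points which are at most $\ve$ apart. Then the curves intersect within arclength $C_0\ve$ of these points.
\end{enumerate}
Since lengths are bounded, the intersection in (T1), when taken in $M$ with $\ve$ bounded, is covered by a bounded number of sets of diameter at most $C_0\ve$.

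\section{Cells and Words}
\label{sec:cells}

\subsection{The Shape of a Cell}

A \emph{lift} of a cell is a connected component of its preimage in the strip.

\begin{lemma}[Shape of Cells]\label{lem:shape}
Let $k,n\ge1$, and let $\tilde A$ be a lift of $A\in\cM_0^n$.
\begin{enumerate}
\item[(a)] The set $\tilde A$ projects homeomorphically onto $A$. It contains a stable curve $S$ with $|S|\ge c\diam A$ and $\tilde A\subset\cN_{C\Lambda^{-n}}(S)$.
\item[(b)] If $\tilde A'$ is a lift of a cell of $\cM_{-k}^0$, then $\tilde A\cap\tilde A'$ is connected (possibly empty) and has diameter at most $C\Lambda^{-\min\{k,n\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curves in (F2) lift to a periodic, locally finite family of graphs $r=f(\vf)$ over $[-\frac\pi2,\frac\pi2]$. This family is not empty, since otherwise all non grazing rays leaving a scatterer in the plane would land on one and the same scatterer. The set $\tilde A$ lies between two consecutive translates of one graph, so it projects injectively.

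Let $f_-$ be the maximum of the graphs to the left of $\tilde A$, and let $f_+$ be the minimum of those to its right. Both are stable curves. The region $\{f_-<r<f_+\}$ contains $\tilde A$ and meets no graph. Therefore
\[
\tilde A=\{(r,\vf):\vf\in I,\ f_-(\vf)<r<f_+(\vf)\},
\]
where $I$ is a component of $\{f_-<f_+\}\cap(-\frac\pi2,\frac\pi2)$. Let $S$ be the graph of $(f_-+f_+)/2$ over $I$. A horizontal chord of $\tilde A$ is mapped by $T^n$ to an unstable curve, which has bounded length. So $f_+-f_-\le C\Lambda^{-n}$ on $I$, by (F1). Moreover, either $|I|=\pi$ or the Lipschitz function $f_+-f_-$ vanishes at an endpoint of $I$. In both cases $\diam\tilde A\le C|I|\le C|S|$. This proves (a).

By time reversal, $\tilde A'=\{\vf\in I',\ g_-<r<g_+\}$ with $g_\pm$ increasing. The slice of $\tilde A\cap\tilde A'$ at height $\vf$ is the interval from $\max\{f_-,g_-\}$ to $\min\{f_+,g_+\}$. It is nonempty exactly when $\vf\in I\cap I'$, $g_-(\vf)<f_+(\vf)$ and $f_-(\vf)<g_+(\vf)$. By monotonicity these conditions define an interval, so $\tilde A\cap\tilde A'$ is connected. The bound on the diameter follows from (a) and (T1).
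\end{proof}

\subsection{The Subshift}

Our alphabet is $\cA=\cM_0^2$. For a word $w=w_0\dots w_{n-1}\in\cA^n$, of length $|w|=n$, set
\[
\cell w=\bigcap_{i=0}^{n-1}T^{-i}w_i,\qquad \cL_n=\{w\in\cA^n:\cell w\ne\emptyset\},\qquad\cL=\bigcup_n\cL_n .
\]
We write $w_{[i,j)}=w_i\dots w_{j-1}$. Let $X\subset\cA^\bZ$ be the set of sequences all of whose subwords are in $\cL$, and let $\sigma$ be the shift. Each $\cell w$ with $w\in\cL$ is open, so it contains a point of $M'$. The itinerary of this point is in $X$. Hence $\cL$ is exactly the language of $X$.

\begin{lemma}[Words are Cells]\label{lem:words}
For $n\ge1$, the map $w\mapsto\cell w$ is a bijection from $\cL_n$ to $\cM_0^{n+1}$. In particular, $X$ has topological entropy $h_*$.
\end{lemma}

\begin{proof}
The sets $\cell w$ are open and disjoint, and their union is $M\setminus\cS_{n+1}$. So we only have to show that they are connected, which is clear for $n=1$.

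Let $w=w_0v\in\cL$, where $\cell v$ is a cell. Then $T\cell w=T(w_0)\cap\cell v$, and $T(w_0)$ is a component of $M\setminus(\cS_{-1}\cup\cS_1)$. One cell of $\cM_0^1$ contains both $T(w_0)$ and $\cell v$; identify it with one of its lifts $\tilde A$. The connected set $T(w_0)$ then lies in a lift $\tilde A'$ of a cell of $\cM_{-1}^0$. Since $\tilde A\cap\tilde A'$ is connected and avoids $\cS_{\pm1}$, it equals $T(w_0)$. Thus $T\cell w=\tilde A'\cap\cell v$, which is connected by Lemma~\ref{lem:shape}(b).
\end{proof}

It follows that $w\mapsto T^{n+1}\cell w$ is a bijection from $\cL_n$ to $\cM_{-n-1}^0$. Time reversal acts on words by $\cell{\bar w}=\cI T^{n+1}\cell w$. It reverses the order of the letters and relabels each of them by $\cI T^2$. If $uv\in\cL$ with $|u|=|v|=n$, then $T^n\cell{uv}$ is connected and avoids $\cS_{\pm n}$. So Lemma~\ref{lem:shape}(b) gives
\begin{equation}\label{eq:diam}
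\diam T^n\cell{uv}\le C\Lambda^{-n}.
\end{equation}

\subsection{Most Words Are Long after Trimming}

Fix $m\ge2$ with $Km\,\#\cA\le\Lambda^{m/2}$. Then fix $\delta_0>0$ so small that every letter has diameter at least $\delta_0$, and every set of diameter less than $\delta_0$ meets at most $Km$ cells of $\cM_{-m}^0$.

A nonempty word $w\in\cL$ is \emph{s-long} if $\diam\cell w\ge\delta_0$. It is \emph{u-long} if $\diam T^{|w|+1}\cell w\ge\delta_0$. By Lemma~\ref{lem:shape}(a), there is $\delta_1>0$ such that $\cell w$ contains a stable curve of length $\delta_1$ in the first case, and $T^{|w|+1}\cell w$ contains an unstable curve of length $\delta_1$ in the second.

\begin{lemma}[Trimming]\label{lem:trim}
Given $N_0\ge1$ and $\eta>0$, there is $N\ge N_0$ such that the following holds for all $n>N$. All but a proportion $\eta$ of the words in $\cL_n$ become s-long when their first $k$ letters are deleted, for some $k\in[N_0,N]$ depending on the word. The same holds with ``u-long'' and ``last $k$ letters''.
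\end{lemma}

\begin{proof}
By time reversal it is enough to prove the first claim. Let $\cG_j$ be the set of s-long words of length $j$.

First, an s-long word $v$ has many left extensions. Take a stable curve $S\subset\cell v$ of length $\delta_1$, and let $k\ge1$. Apart from the finite set $S\cap\cS_{-k}$, it is covered by the sets $T^k\cell{uv}$ with $|u|=k$. Each of these lies in a cell of $\cM_{-k}^0$. By Lemma~\ref{lem:shape}(a) and (T1), it covers a length at most $C\Lambda^{-k}$ of $S$. Therefore
\begin{equation}\label{eq:many}
\#\cL_{j+k}\ge c\Lambda^k\,\#\cG_j .
\end{equation}

Second, a word $v$ which is not s-long has few left extensions. If $uv\in\cL$ and $|u|=m$, then the cell $T^m\cell{u_{[0,m-1)}}\in\cM_{-m}^0$ meets $\cell v$. This leaves at most $Km\,\#\cA\le\Lambda^{m/2}$ choices for $u$.

For $w\in\cL_n$ with $n>N_0$, let $k(w)$ be the least $k\ge N_0$ such that $w_{[k,n)}$ is s-long. It exists because single letters are s-long. We build a word with $k(w)=k$ from right to left. Choose $w_{[k,n)}\in\cG_{n-k}$, and then the letter $w_{k-1}$. Next add blocks of $m$ letters, as long as the current word starts at an index at least $\max\{N_0,m\}$. Finally choose the remaining letters. Each block is attached to a word which is not s-long. Using \eqref{eq:many}, we get
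\[
\#\{w\in\cL_n:k(w)=k\}\le(\#\cA)^{1+N_0+m}\Lambda^{k/2}\,\#\cG_{n-k}\le C(N_0)\Lambda^{-k/2}\,\#\cL_n .
\]
Now sum over $k>N$.
\end{proof}

Since $\cG_1=\cA$, the bound \eqref{eq:many} also shows that $h_*\ge\log\Lambda>0$.

\section{Crossing of Curves --- Splicing of Words}
\label{sec:cross}

This section contains the only use of (F4).

\begin{proposition}[Crossing]\label{prop:cross}
For every $\delta>0$ there are $n_\delta\ge1$ and $\rho_\delta>0$ with the following property. Let $U$ be an unstable curve and $S$ a stable curve, both of length at least $\delta$, and let $n\ge n_\delta$. Then there is a subcurve $U'\subset U\setminus\cS_n$ such that $T^nU'$ has radius at least $\rho_\delta$ at some point of $S$.
\end{proposition}

Mixing will provide an orbit which goes from near $U$ to near $S$ and keeps clear of the singularities. The curve $U$ can then be carried along this orbit.

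\subsection{Orbits Which Keep Clear of Singularities}

Set $\kappa=C_1/2$. The following lemma is a finite time version of the usual estimate on the size of invariant manifolds \cite[\S4.12]{CM}.

\begin{lemma}\label{lem:nocut}
Let $n\ge1$ and $a>0$.
\begin{enumerate}
\item[(a)] Let $U$ be an unstable curve of radius at least $a\Lambda^{-n}$ at $y$. Assume that $d(T^ky,\cS_1)\ge a\Lambda^{k-n}$ for $0\le k<n$. Then there is a subcurve $U'\subset U\setminus\cS_n$ containing $y$ such that $T^nU'$ has radius at least $\kappa a$ at $T^ny$, and $d(T^kz,T^ky)\le\frac a2\Lambda^{k-n}$ for $z\in U'$ and $0\le k\le n$.
\item[(b)] Assume that $d(T^kx,\cS_{-1})\ge a\Lambda^{-k}$ for $1\le k\le n$. Then there is a stable curve $V\subset M\setminus\cS_n$ of radius at least $\kappa a$ at $x$, such that $d(T^kz,T^kx)\le\frac a2\Lambda^{-k}$ for $z\in V$ and $0\le k\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
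(a) On one side of $y$, let $W$ be the maximal arc of $U\setminus\cS_n$ starting at $y$. If $W$ reaches the end of $U$, then $|W|\ge a\Lambda^{-n}$. Otherwise its other endpoint $z$ is in $\cS_n$. Let $k<n$ be the first time with $T^kz\in\cS_1$. Then $T^k$ is continuous at $z$, so $|T^kW|\ge a\Lambda^{k-n}$. In both cases (F1) gives $|T^nW|\ge C_1a$. Shorten $W$ until $|T^nW|=\kappa a$. Then $|T^kW|\le\frac a2\Lambda^{k-n}$ for $0\le k\le n$, again by (F1). Do the same on the other side of $y$.

(b) Since $\cS_0\subset\cS_{-1}$, a straight stable segment of radius $a\Lambda^{-n}$ at $T^nx$ fits in $M$. Apply the time reversal of (a) to it.
\end{proof}

Let $\Gamma^+(a)$ be the set of $x\in M'$ such that
\begin{equation}\label{eq:Gamma}
d(T^kx,\cS_1)\ge a\Lambda^{-k}\quad(k\ge0),\qquad d(T^kx,\cS_{-1})\ge a\Lambda^{-k}\quad(k\ge1),
\end{equation}
and let $\Gamma^-(a)=\cI\,\Gamma^+(a)$.

\begin{lemma}\label{lem:abund}
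Let $\delta,\theta\in(0,1)$. For every small enough $a>0$, there is a finite family $\cR$ of subsets of $\Gamma^+(a)$, each of positive $\musrb$-measure, with the following property. Every unstable curve $U$ with $|U|\ge\delta$ has a point $q$ at which its radius is at least $\delta/3$, and such that some $R\in\cR$ lies within distance $\theta a$ of $q$.
\end{lemma}

\begin{proof}
Put $\ve=\theta a/2$. Let $U_0$ be the middle third of a subcurve of $U$ of length $\delta$. It is at distance at least $c\delta$ from $\cS_0$. So there is $c_\delta>0$ such that, for $\ve$ small in terms of $\delta$, every Borel set $U_1\subset U_0$ of length at least $\delta/6$ satisfies
\[
\musrb(\cN_\ve(U_1))\ge c_\delta\ve .
\]

By (F2), we have $\musrb(\cN_t(\cS_{\pm1}))\le Ct$ for all $t>0$. By invariance, the points which violate \eqref{eq:Gamma} for some $k>J$ have measure at most $Ca\Lambda^{-J}$. Fix $J$, depending only on $\delta$ and $\theta$, so that this is less than $c_\delta\ve$.

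By (F2) and (T1), there is $t>0$, depending only on $J$ and $\delta$, such that the set $U_1=U_0\setminus\cN_{2t}(\cS_{J+1})$ has length at least $\delta/6$. The distances in \eqref{eq:Gamma} with $k\le J$ are continuous and positive on the compact set $M\setminus\cN_t(\cS_{J+1})$. So, for $a$ small independently of $U$, all points of $\cN_\ve(U_1)$ satisfy \eqref{eq:Gamma} for $k\le J$. We conclude that $\cN_\ve(U_1)\cap\Gamma^+(a)$ has positive measure.

Partition $\Gamma^+(a)$ into finitely many Borel sets of diameter at most $\ve$, and let $\cR$ consist of those of positive measure. One of them meets $\cN_\ve(U_1)$, so it lies within $2\ve=\theta a$ of a point $q\in U_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
We may assume $\delta<1$. Take $\theta=\kappa/(8C_0)$, and take $a<\delta/6$ small enough for Lemma~\ref{lem:abund}. By (F4), there is $n_\delta$ such that $R\cap T^{-n}(\cI R')\ne\emptyset$ for all $R,R'\in\cR$ and $n\ge n_\delta$. We also require $\Lambda^{-n_\delta}\le\theta$.

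Let $n\ge n_\delta$, and apply Lemma~\ref{lem:abund} to $U$ and to $\cI S$. We obtain points $q\in U$ and $q'\in S$, at which these curves have radius at least $\delta/3$, and a point $x$ with
\[
x\in\Gamma^+(a),\qquad T^nx\in\Gamma^-(a),\qquad d(x,q)\le\theta a,\qquad d(T^nx,q')\le\theta a .
\]
In particular, $d(T^kx,\cS_1)\ge a\max\{\Lambda^{-k},\Lambda^{k-n}\}$ for $0\le k<n$.

Let $V$ be the stable curve through $x$ given by Lemma~\ref{lem:nocut}(b). By (T2), it meets $U$ at a point $y$ within arclength $\kappa a/8$ of $q$. So $U$ has radius at least $a$ at $y$. For $0\le k<n$,
\[
d(T^ky,\cS_1)\ge d(T^kx,\cS_1)-\tfrac a2\Lambda^{-k}\ge\tfrac12d(T^kx,\cS_1)\ge\tfrac a2\Lambda^{k-n}.
\]
Lemma~\ref{lem:nocut}(a), with $a/2$ in place of $a$, gives $U'\subset U\setminus\cS_n$ such that $T^nU'$ has radius at least $\kappa a/2$ at $T^ny$. Moreover, $d(T^ny,q')\le\frac a2\Lambda^{-n}+\theta a\le2\theta a$. By (T2), the curve $T^nU'$ meets $S$ within arclength $\kappa a/4$ of $T^ny$. So we may take $\rho_\delta=\kappa a/4$.
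\end{proof}

\subsection{Splicing}

\begin{definition}\label{def:splice}
Let $\cL$ be the language of a subshift. A pair of words $(u,v)$ is \emph{$N$-spliceable} if some word of $\cL$, of length $|u|+|v|$, agrees with $uv$ except possibly in the last $N$ letters of $u$ and the first $N$ letters of $v$. The subshift has the \emph{splicing property} if for every $\eta>0$ there is $N$ such that, for all $n,n'\ge1$, all but a proportion $\eta$ of the pairs in $\cL_n\times\cL_{n'}$ are $N$-spliceable.
\end{definition}

For parts (c) and (d) of Theorem~\ref{thm:main}, we shall also insert a given word between $u$ and $v$. Call $w\in\cL$ \emph{$a$-regular} if some $x\in\cell w$ satisfies $d(T^ix,\cS_{-1}\cup\cS_1)\ge a$ for $0\le i\le|w|+1$. Every nonempty word of $\cL$ is $a$-regular for some $a>0$, because $\cell w$ meets $M'$.

\begin{proposition}[Splicing]\label{prop:splice}\leavevmode
\begin{enumerate}
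\item[(a)] The billiard subshift $X$ has the splicing property.
\item[(b)] For every $a>0$ there is $N$ such that the following holds for every $a$-regular word $w$ and all $n,n'>N$. For at least half of the pairs $(u,v)\in\cL_n\times\cL_{n'}$, the word $uwv$ can be turned into a word of $\cL$ by altering only the last $N$ letters of $u$ and the first $N$ letters of $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Apply Lemma~\ref{lem:trim} with $N_0=n_{\delta_1}$ and $\eta/2$ to get $N$. If $n\le N$ or $n'\le N$, every pair is $N$-spliceable, since words extend on both sides. Otherwise, for all but a proportion $\eta$ of the pairs, we obtain a u-long word $u'$ by deleting the last $k$ letters of $u$, and an s-long word $v'$ by deleting the first $l$ letters of $v$, with $k,l\in[N_0,N]$. Choose an unstable curve $U\subset T^{|u'|+1}\cell{u'}$ and a stable curve $S\subset\cell{v'}$, both of length $\delta_1$. Proposition~\ref{prop:cross} gives $y\in U\setminus\cS_{k+l-1}$ with $T^{k+l-1}y\in S$. The point $T^{-|u'|-1}y$ then belongs to $\cell{u'zv'}$ for some word $z$ of length $k+l$.

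(b) Let $x\in\cell w$ be as in the definition of regularity, and let $j=|w|+1$. Lemma~\ref{lem:nocut}(b) gives a stable curve $V\subset M\setminus\cS_j$ of radius at least $\kappa a$ at $x$. It lies in the cell $\cell w$, and $d(T^iy,\cS_1)\ge a/2$ for $y\in V$ and $0\le i<j$. Put
\[
\delta=\min\{\delta_1,\kappa a\},\qquad a'=\min\{\rho_\delta,a/2\},\qquad\delta'=\min\{\delta_1,\kappa a'\}.
\]
Apply Lemma~\ref{lem:trim} with $N_0=1+\max\{n_\delta,n_{\delta'}\}$ and $\eta=1/4$. The resulting $N$ depends only on $a$. For at least half of the pairs, we obtain $u',v',k,l,U,S$ as in (a).

By Proposition~\ref{prop:cross}, a subcurve of $U\setminus\cS_{k-1}$ is mapped by $T^{k-1}$ to a curve of radius at least $\rho_\delta$ at a point of $V$. By Lemma~\ref{lem:nocut}(a), with $a'$ in place of $a$, this image has a subcurve $W\subset\cell w$ with $|T^jW|\ge\delta'$. By Proposition~\ref{prop:cross} again, some point of $T^jW\setminus\cS_{l-1}$ is mapped into $S$ by $T^{l-1}$. Its orbit realises a word $u'zwz'v'$ with $|z|=k$ and $|z'|=l$.
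\end{proof}

\section{Subshifts with the Splicing Property}
\label{sec:shift}

\emph{In this section, $X\subset\cA^\bZ$ is any subshift with the splicing property, $\cL$ is its language, and $h$ is its topological entropy.} We write $[w]=\{\omega\in X:\omega_{[0,|w|)}=w\}$. We identify a set of words of equal length with the union of their cylinders.

We recall two standard facts \cite[Chapter~8]{Wa}. A subshift has a measure of maximal entropy. Almost every ergodic component of such a measure also has maximal entropy.

\subsection{Counting and Uniqueness}

\begin{lemma}[Counting]\label{lem:count}
There is $C_2\ge1$ such that $e^{nh}\le\#\cL_n\le C_2e^{nh}$ for all $n$.
\end{lemma}

\begin{proof}
The lower bound follows from $\#\cL_{n+n'}\le\#\cL_n\,\#\cL_{n'}$. For the upper bound, take $N$ corresponding to $\eta=1/2$. A word of $\cL_{n+n'}$ is obtained by splicing from at most $(\#\cA)^{2N}$ pairs in $\cL_n\times\cL_{n'}$. Hence $\#\cL_n\,\#\cL_{n'}\le C_2\,\#\cL_{n+n'}$, with $C_2=2(\#\cA)^{2N}$. Iterating gives $(\#\cL_n/C_2)^k\le\#\cL_{kn}$. Take $k$-th roots and let $k\to\infty$.
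\end{proof}

\begin{lemma}[Uniqueness]\label{lem:unique}
For every $p\ge1$, the system $(X,\sigma^p)$ has exactly one measure of maximal entropy. Consequently, $(X,\sigma)$ has a unique measure of maximal entropy $\mu$, and $\mu$ is ergodic for all powers of $\sigma$.
\end{lemma}

\begin{proof}
Let $\nu$ be $\sigma^p$-invariant with entropy $ph$, and let $n$ be a multiple of $p$. The partition into cylinders of length $n$ has $\nu$-entropy at least $nh$. So, if $E\subset\cL_n$ and $\nu(E)\ge1/2$, then
\[
nh\le\log2+\nu(E)\log\#E+(1-\nu(E))\log(C_2e^{nh}).
\]
This gives $\#E\ge(2C_2)^{-2}e^{nh}$. Thus
\begin{equation}\label{eq:big}
\nu(E)\ge1/2\quad\Longrightarrow\quad\#E\ge b\,\#\cL_n,\qquad\text{where }b=(4C_2^3)^{-1}.
\end{equation}
Fix $N$ corresponding to $\eta=b^2/2$ in Definition~\ref{def:splice}.

If uniqueness fails, there are two distinct ergodic measures $\nu$ and $\nu'$ of maximal entropy for $\sigma^p$. They are mutually singular. Let $J$ be a large multiple of $3$. Approximate a set which separates $\nu$ from $\nu'$ by a union of cylinders, and shift it by a power of $\sigma^p$. We find a multiple $\ell\ge N$ of $p$, and disjoint sets $E,E'\subset\cL_\ell$, such that $\nu(E)$ and $\nu'(E')$ both exceed $1-1/(2J)$.

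View words as sequences of blocks of length $\ell$. For $1\le j<J$, let $E_j\subset\cL_{j\ell}$ consist of the words all of whose blocks are in $E$. Define $E'_j$ in the same way from $E'$. By invariance, $\nu(E_j)\ge1/2$ and $\nu'(E'_{J-j})\ge1/2$. By \eqref{eq:big} and the choice of $N$, the number of $N$-spliceable pairs in $E_j\times E'_{J-j}$ is at least
\[
\tfrac{b^2}2\,\#\cL_{j\ell}\,\#\cL_{(J-j)\ell}\ge\tfrac{b^2}2e^{J\ell h}.
\]
Splicing them yields a set $F_j\subset\cL_{J\ell}$ with $\#F_j\ge\frac{b^2}2(\#\cA)^{-2N}e^{J\ell h}$.

In a word of $F_j$, the blocks numbered $1,\dots,j-1$ are in $E$, and those numbered $j+2,\dots,J$ are in $E'$. Looking at block $j+2$, we see that $F_j\cap F_{j'}=\emptyset$ when $j'\ge j+3$. Summing over $j=1,4,\dots,J-2$ and using Lemma~\ref{lem:count}, we obtain
\[
\frac J3\cdot\frac{b^2}2(\#\cA)^{-2N}\le C_2 .
\]
Since $b$ and $N$ do not depend on $J$, this is false for large $J$.

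Finally, the measure of maximal entropy of $\sigma$ has maximal entropy for each $\sigma^p$. Being the only such measure, it is ergodic for $\sigma^p$.
\end{proof}

Choose one point in each cylinder of length $n$, put the uniform probability on these points, and average over $n$ shifts. By the proof of the variational principle \cite[Theorem~8.6]{Wa}, every limit point of these measures has maximal entropy. They therefore converge to $\mu$, so that
\begin{equation}\label{eq:freq}
\mu[w]=\lim_{n\to\infty}\frac1{n\,\#\cL_n}\sum_{i=0}^{n-|w|}\#\{z\in\cL_n:z_{[i,i+|w|)}=w\}.
\end{equation}
The $i$-th summand is at most $\#\cL_i\,\#\cL_{n-i-|w|}$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:upper}
\mu[w]\le C_2^2e^{-|w|h}\qquad\text{for all }w\in\cL .
\end{equation}

\subsection{The Bernoulli Property}

We use two classical theorems about a stationary process on a finite alphabet. First, its past and future tail $\sigma$-algebras coincide modulo null sets, both being the Pinsker algebra \cite{RS}. Second, suppose that the process is \emph{weak Bernoulli}, that is,
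\begin{equation}\label{eq:WB}
\lim_{g\to\infty}\ \sup_n\ \sum_{Y,Y'}|\mu(Y\cap Y')-\mu(Y)\mu(Y')|=0,
\end{equation}
where $Y$ and $Y'$ range over the cylinders on the coordinates $[-g-n,-g)$ and $[g,g+n)$ respectively. Then it is isomorphic to a Bernoulli shift \cite{FO}.

\begin{lemma}[Bernoulli Property]\label{lem:bern}
The measure $\mu$ is weak Bernoulli, and hence Bernoulli.
\end{lemma}

\begin{proof}
Let $\mu^-$ and $\mu^+$ be the laws of $(\omega_i)_{i<0}$ and $(\omega_i)_{i\ge0}$. Let $\bar\mu=\mu^-\times\mu^+$, a measure on $\cA^\bZ$. The $\mu$-entropy $H_n$ of the partition into cylinders of length $n$ satisfies $nh\le H_n\le nh+\log C_2$. Let $f_n$ be the density of $\mu$ with respect to $\bar\mu$ on the coordinates $[-n,n)$. Then
\[
\int f_n\log f_n\,d\bar\mu=2H_n-H_{2n}\le2\log C_2 .
\]
The martingale $(f_n)$ is therefore uniformly integrable, and $\mu=f\bar\mu$ for some $f\in L^1(\bar\mu)$.

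Suppose the Pinsker algebra has no atom. Then, for every $q$, it contains a partition into $q$ sets $P_i$ of measure $1/q$. Modulo $\mu$, each $P_i$ equals a set $P_i^-$ determined by the past, and also a set $P_i^+$ determined by the future. The set $\bigcup_i(P_i^-\cap P_i^+)$ has $\mu$-measure $1$ and $\bar\mu$-measure at most $1/q$. For large $q$, this contradicts $\mu\ll\bar\mu$. So the Pinsker algebra has an atom. Some power of $\sigma$ fixes this atom, which thus has full measure by Lemma~\ref{lem:unique}. Hence both tails are trivial.

Let $\mathbb E_g$ be the conditional expectation, for $\bar\mu$, given the coordinates outside $[-g,g)$. Suppose $\phi$ is the product of a bounded function of the past and a bounded function of the future. The reverse martingale theorem, applied to each factor, gives $\mathbb E_g\phi\to\int\phi\,d\bar\mu$ in $L^1(\bar\mu)$. Such products span a dense subspace, and $\mathbb E_g$ is a contraction. Thus $\|\mathbb E_gf-1\|_{L^1(\bar\mu)}\to0$. This norm bounds the sum in \eqref{eq:WB} for every $n$.
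\end{proof}

\section{The Measure $\mu_*$}
\label{sec:measure}

We return to the billiard subshift $X$. By Lemma~\ref{lem:words} and Proposition~\ref{prop:splice}(a), Section~\ref{sec:shift} applies to it, with $h=h_*$. Let $\mu$ be its measure of maximal entropy.

\subsection{Existence, Uniqueness and the Bernoulli Property}
\label{sec:ab}

For $\omega\in X$, the closures of the nested sets $T^n\cell{\omega_{[-n,n)}}$ have a single common point $\pi(\omega)$, by \eqref{eq:diam}. The map $\pi:X\to M$ is continuous. If $\pi(\omega)\notin\cS_1$, then $T$ is continuous at $\pi(\omega)$, and so $\pi(\sigma\omega)=T\pi(\omega)$. Set
\[
X'=\{\omega\in X:\pi(\sigma^k\omega)\notin\cS_1\text{ for all }k\in\bZ\}.
\]
If $\omega\in X'$, then $\pi(\omega)\in M'$. The point $T^k\pi(\omega)$ lies in the closure of the cell $\omega_k$ and not in $\cS_2$, so it lies in $\omega_k$. Conversely, the itinerary of any $x\in M'$ belongs to $X'$ and projects to $x$. Thus $\pi$ is a Borel isomorphism from $(X',\sigma)$ to $(M',T)$, whose inverse is the itinerary map. It remains to show that the complements of $X'$ and $M'$ are negligible.

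Let $\mathsf K(\ve,j)$ be the largest number of cells $\cell v$, with $v\in\cL_j$, that a set of diameter at most $\ve$ can meet.

\begin{lemma}\label{lem:nbhd}
For each $k\ge1$ there is $D_k$ such that, for all $\ve\in(0,1)$ and $j\ge1$,
\[
\mu\bigl(\pi^{-1}\cN_\ve(\cS_k)\bigr)\le D_k\,\mathsf K(\ve,j)\,e^{-jh_*}.
\]
In particular, $\mu(X')=1$.
\end{lemma}

\begin{proof}
Choose $n$ with $\Lambda^{-n}\le\ve$. For $u\in\cL_n$, the set $T^n\cell u$ lies in a cell of $\cM_{-n}^0$, and hence within $C\ve$ of an unstable curve. By (F2) and (T1), the set $Z_u=T^n\cell u\cap\cN_\ve(\cS_k)$ is covered by $D_k'$ sets of diameter at most $\ve$, where $D_k'$ depends only on $k$.

Suppose that $\pi(\omega)\in\cN_\ve(\cS_k)$, and put $u=\omega_{[-n,0)}$ and $v=\omega_{[0,j)}$. Since $\pi(\omega)$ is in the closure of $T^n\cell u\cap\cell v$, the cell $\cell v$ meets $Z_u$. So there are at most $C_2e^{nh_*}D_k'\mathsf K(\ve,j)$ possible words $uv$. By \eqref{eq:upper}, each has measure at most $C_2^2e^{-(n+j)h_*}$. This proves the bound.

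By (F3), we have $\mathsf K(\ve,j)\le K(j+1)$ when $\ve$ is small in terms of $j$. Letting $j\to\infty$ and using $h_*>0$, we get $\mu(\pi^{-1}\cS_1)=0$. By invariance, $\mu(X')=1$.
\end{proof}

\begin{lemma}\label{lem:grazing}
A $T$-invariant probability measure carried by $M\setminus M'$ has zero entropy.
\end{lemma}

\begin{proof}
Let $n\ge1$ and $x\in\cS_0\cap T^{-n}\cS_0$. If $Tx\in\cS_0$, then the flight from $x$ to $Tx$ is tangent to two scatterers. By finite horizon, there are finitely many such flights. Otherwise $n\ge2$, and $Tx\in(\cS_{-1}\cap\cS_{n-1})\setminus\cS_0$, which is a finite set by (F2). So only countably many points of $\cS_0$ return to $\cS_0$. By Poincar\'e recurrence, the measure is carried by the orbits of these points. It is therefore purely atomic, and a countable combination of periodic orbits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and (b)]
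Put $\mu_*=\pi_*\mu$. By Lemma~\ref{lem:nbhd}, the system $(T,\mu_*)$ is isomorphic to $(\sigma,\mu)$. It has entropy $h_*$, and it is Bernoulli by Lemma~\ref{lem:bern}.

Let $\nu$ be any $T$-invariant probability measure, and put $t=\nu(M')$. If $t=0$, then $h_\nu(T)=0<h_*$. If $t>0$, let $\nu'$ be the normalised restriction of $\nu$ to $M'$. Since entropy is affine, Lemma~\ref{lem:grazing} gives $h_\nu(T)=t\,h_{\nu'}(T)$. Transporting $\nu'$ to $X'$, we find $h_{\nu'}(T)\le h_*$, with equality only if $\nu'=\mu_*$. So $h_\nu(T)\le h_*$, with equality only if $\nu=\mu_*$.
\end{proof}

\subsection{Full Support --- Comparison with $\musrb$}
\label{sec:cd}

Note that $\mu_*(\cell w)=\mu[w]$. Let $w$ be $a$-regular, and take $N$ from Proposition~\ref{prop:splice}(b). For $N<i<n-|w|-N$, the $i$-th summand in \eqref{eq:freq} is at least
\[
\tfrac12(\#\cA)^{-2N}\,\#\cL_i\,\#\cL_{n-i-|w|}\ge\tfrac12(\#\cA)^{-2N}e^{(n-|w|)h_*}.
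\]
With Lemma~\ref{lem:count} and \eqref{eq:upper}, this gives $c_a>0$, depending only on $a$, such that
\begin{equation}\label{eq:gibbs}
c_ae^{-|w|h_*}\le\mu_*(\cell w)\le C_2^2e^{-|w|h_*}\qquad\text{for all $a$-regular }w .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c) and (d)]
A nonempty open set contains a point of $M'$. If $\omega$ is the itinerary of this point, then by \eqref{eq:diam} the open set contains $T^n\cell{\omega_{[-n,n)}}$ for large $n$. This set has positive measure by \eqref{eq:gibbs} and invariance, which proves (c).

Now let $x\in M'$ have period $p$ and itinerary $\omega$. Its orbit is finite and avoids $\cS_{-1}\cup\cS_2$. So all subwords of $\omega$ are $a$-regular for one value of $a$. For small $\ve>0$, consider the Bowen balls
\[
\mathcal B_n=\{y\in M:d(T^ky,T^kx)<\ve\text{ for }0\le k\le n\}.
\]
By \eqref{eq:diam}, there is $j$ such that, for all $n\ge1$,
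\[
T^j\cell{\omega_{[-j,n+j)}}\subset\mathcal B_n\subset\cell{\omega_{[0,n)}}.
\]
Hence \eqref{eq:gibbs} gives $-\frac1n\log\mu_*(\mathcal B_n)\to h_*$.

On the other hand, $T^p$ is a $C^2$ diffeomorphism near its hyperbolic fixed point $x$. It preserves $\musrb$, so its eigenvalues at $x$ have moduli $e^{\pm p\lambda_x}$. A planar $C^2$ diffeomorphism is $C^1$ conjugate to its derivative near a hyperbolic fixed point \cite{Ha}. In the linearising coordinates, $\mathcal B_{ip}$ contains, and is contained in, rectangles with sides comparable to $1$ and $e^{-ip\lambda_x}$, uniformly in $i$. Thus $-\frac1{ip}\log\musrb(\mathcal B_{ip})\to\lambda_x$. If $\mu_*=\musrb$, it follows that $\lambda_x=h_*$.
\end{proof}

\subsection{Neighbourhoods of Singularities (Theorem~\ref{thm:nbhd})}
\label{sec:nbhd}

As in \cite[\S5.1]{BD}, the point is that a nearly grazing collision can at worst replace a distance by its square root. More precisely, if $x$ and $y$ lie in the same cell of $\cM_0^1$, then
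\begin{equation}\label{eq:holder}
d(Tx,Ty)\le Cd(x,y)^{1/2},\qquad\text{and}\quad d(Tx,Ty)\le Cd(x,y)\ \text{ if }|\vf(Tx)|\le\vf_0 .
\end{equation}
Indeed, the rays of $x$ and $y$ land on the same scatterer in the plane. Consider a line of direction $\psi$ entering this scatterer with angle $\vf$, at a point of curvature $\cK$. Its signed distance to the origin is a Lipschitz function $G(\psi,\vf)$ with $|\partial_\vf G|=\cos\vf/\cK$. It follows that $|\sin\vf(Tx)-\sin\vf(Ty)|\le Cd(x,y)$. The point of impact is a Lipschitz function of $(\psi,\vf)$, and \eqref{eq:holder} follows.

\begin{proof}[Proof of Theorem~\ref{thm:nbhd}]
Choose $\zeta>0$ with $2^{s_0\gamma}<e^{h_*-\zeta}$. By (F3), there are $j_1\ge1$ and $\delta_2\in(0,1)$ with $\mathsf K(\delta_2,j_1)\le e^{\zeta j_1}$.

Let $Z$ have diameter at most $\ve$, and let $w\in\cL_i$. Among $i$ consecutive collisions, at most $s_0i+n_0$ satisfy $|\vf|>\vf_0$. Iterating \eqref{eq:holder}, we get
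\[
\log\diam T^i(Z\cap\cell w)\le Ci-2^{-s_0i-n_0}|\log\ve| .
\]
So there is $C_3$ such that, if $|\log\ve|\ge C_3\,j\,2^{s_0j}$, all these diameters with $i\le j$ are at most $\delta_2$. Counting the words whose cells meet $Z$ in blocks of length $j_1$, we obtain $\mathsf K(\ve,j)\le Ce^{\zeta j}$.

It suffices to treat small $\ve$. Take the largest $j$ with $C_3\,j\,2^{s_0j}\le|\log\ve|$. For $k\ge1$, Lemma~\ref{lem:nbhd} and the choice of $\zeta$ give
\[
\mu_*(\cN_\ve(\cS_k))\le Ce^{-(h_*-\zeta)j}\le C|\log\ve|^{-\gamma}.
\]
By uniqueness, $\cI_*\mu_*=\mu_*$, which gives the bound for $k\le-1$. The case $k=0$ follows from $\cS_0\subset\cS_1$. Finally, if $h_*>s_0\log2$, we may take $\gamma>1$. Then $\int_1^\infty\mu_*(\cN_{e^{-t}}(\cS_{\pm1}))\,dt<\infty$, so $\mu_*$ is adapted.
\end{proof}

\end{document}
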